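\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\title{Sharp Bounds for the Attractor of a Nonlocal\\ Kuramoto-Sivashinsky Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\La}{\Lambda}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\psum}{{\textstyle\sum}'}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill\hbox{\vrule width 6pt height 6pt depth 0pt}\medskip}

\begin{document}
\maketitle

\noindent{\bf Running Head}: Sharp Bounds for a Kuramoto-Sivashinsky Attractor

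\begin{abstract}
We study the Kuramoto-Sivashinsky equation of period $L$ with a destabilizing nonlocal term of strength $\alpha\ge0$. For large $L$ the dimension of its maximal attractor is shown to be of exact order $(1+\alpha)L$. Space-time averages of every power of the solution and of its derivatives are bounded independently of $L$. For fixed $\alpha$, the absorbing ball has radius $O(\sqrt{L\log L})$ in $L^2$ and $O(\log L)$ in $L^\infty$. For the usual equation, $\alpha=0$, we construct solutions on the attractor whose amplitude is of order $\log L$. The $L^\infty$ estimate is therefore sharp, and the conjectured uniform bound on the amplitude is false.
\end{abstract}

\noindent{\bf Key words}: nonlocal term, maximal attractor, dimension, absorbing set, Hopf-Lax formula, modulated rolls

\section{Introduction}

This paper concerns the long time behavior of $L$-periodic solutions of
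\begin{equation}\label{ks}
u_t+u_{xxxx}+u_{xx}+uu_x+\alpha\mathcal H(u_{xxx})=0,\qquad\alpha\ge0,
\end{equation}
a model for a falling liquid film in an electric field. Here $\mathcal H$ is the Hilbert transform, normalized so that $\La=\mathcal H\p_x$ has symbol $|k|$. The linear growth rate $k^2+\alpha|k|^3-k^4$ is positive for $0<|k|<k_\alpha=\frac12(\alpha+\sqrt{\alpha^2+4})$. For $\alpha=0$, (\ref{ks}) is the usual Kuramoto-Sivashinsky equation.

Duan and Ervin \cite{DE} proved that (\ref{ks}) has a maximal attractor for each value of the conserved mean of $u$, and bounded its dimension in terms of $\alpha$ and $L$; see also \cite{TP}. By Galilean invariance these attractors differ only by additive constants. We take the mean to be zero and write $\cA$ for the attractor in $L^2(0,L)$.

The dependence on $L$ has been studied mostly for $\alpha=0$. It has been conjectured that $\dim\cA=O(L)$, and that $\|u\|_\infty$ is bounded on $\cA$ independently of $L$; see \cite{CT}. Michelson \cite{M} proved such an amplitude bound for steady states. Absorbing balls in $L^2$ were found in \cite{NST,I,G}. Their radius was reduced to $O(L^{8/5})$ in \cite{CEES}, to $O(L^{3/2})$ in \cite{BG}, to $o(L^{3/2})$ in \cite{GO}, and recently to $O(L^{5/6})$ by Ingimarson, Kukavica and Xu \cite{IKX}. The conjectured radius is $O(L^{1/2})$. Otto \cite{O} and Goldman, Josien and Otto \cite{GJO} bounded the space-time average of $|\La^su|^2$ by a power of $\log L$ for $1/3<s\le2$. The conjecture stated in \cite{GJO} is that this average is $O(1)$ for every $s\ge0$.

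Put $\mu=1+\alpha$. In the following statements all constants are positive and independent of $\alpha$, $L$ and the solution.

\begin{theorem}\label{Tdim}
The Hausdorff and fractal dimensions of $\cA$ satisfy
\[
2\Big(\Big\lceil\frac{k_\alpha L}{2\pi}\Big\rceil-1\Big)\le\dim_H\cA\le\dim_F\cA\le C\mu L .
\]
\end{theorem}

Since $\mu/2\le k_\alpha\le\mu$, this is optimal in both parameters.

\begin{theorem}\label{Tup}
Every solution of (\ref{ks}) with zero mean satisfies, for $t\ge\mu^{-4}$,
\begin{align}
\|u(t)\|_\infty&\le C\mu^3\log(2+\mu L)+CL/t,\label{sup}\\
\|u(t)\|_2&\le C\mu^3\sqrt{L\log(2+\mu L)}+CL^{3/2}/t.\label{l2}
\end{align}
Moreover, for each integer $n\ge0$,
\begin{equation}\label{avg}
\limsup_{T\to\infty}\ \sup_{u(0)}\ \frac1{TL}\int_{\mu^{-4}}^T\int_0^L
\exp\Big(c_n\mu^{-3}|\p_x^nu|^{3/(3+n)}\Big)dx\,dt\le C .
\end{equation}
\end{theorem}

By interpolation, (\ref{avg}) proves the conjecture of \cite{GJO} for all $s\ge0$.

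\begin{theorem}\label{Tlow}
Let $\alpha=0$. For all sufficiently large $L$,
\[
c\log L\le\sup_{u\in\cA}\|u\|_\infty\le C\log L .
\]
\end{theorem}

The upper bounds rest on one fact: the primitive of $u$ follows the Hopf-Lax formula of the inviscid equation, with an error per unit time that is bounded by an absolute constant. The comparison with entropy solutions of Burgers' equation originates with Giacomelli and Otto \cite{GO}. The device of weighting the energy by a function of the primitive comes from \cite{GO} and from De Lellis, Otto and Westdickenberg \cite{DOW}. Logarithmic growth of velocities is known for Hamilton-Jacobi equations with a bounded potential \cite{KKS}, and this suggested (\ref{sup}). The lower bound uses the modulation equations for periodic steady states \cite{FST}, phase coordinates as in \cite{BJNRZ}, and Fourier weights of the type introduced in \cite{FT}.

Section 2 contains a local energy estimate and Section 3 the comparison with the Hopf-Lax formula. Theorem \ref{Tup} is proved in Section 4, Theorem \ref{Tdim} in Section 5 and Theorem \ref{Tlow} in Section 6. Section 7 says what remains open.

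\section{A Local Energy Estimate}

Solutions of (\ref{ks}) with $L^2$ data are unique, global, and smooth for $t>0$; see \cite{DE,T}. We may therefore work with smooth data. Consider
\begin{equation}\label{h}
h_t+\tfrac12h_x^2+\nu h_{xxxx}=a\nu^{1/2}\La^2h+b\nu^{3/4}\La^3h,\qquad0<\nu\le1 .
\end{equation}
A \emph{solution} of (\ref{h}) is a smooth function for which $u=h_x$ is periodic in $x$, with any period and any mean. We put $\e=|a|+|b|$ and write (\ref{h}) as
\[
h_t+\tfrac12u^2+J_x=0,\qquad J=\nu u_{xx}+j,\qquad j=a\nu^{1/2}u+b\nu^{3/4}\La u .
\]
Any function of $t$ alone may be subtracted from $j$. Besides translations and the addition of constants, we use three changes of variables:
\begin{itemize}
\item[(S1)] $h(x+c(t-1),t)-cx-\frac12c^2(t-1)$, which preserves (\ref{h});
\item[(S2)] $r^2h(rx,r^4t)$ with $0<r\le1$, which replaces $(a,b)$ by $(r^2a,rb)$;
\item[(S3)] $K^{-1}h(K^{1/2}x,t)$, which replaces $\nu$ by $\nu K^{-2}$.
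\end{itemize}
If $W=W(x,t,h)$ has compact support in $x$, integration by parts gives
\begin{equation}\label{id}
\frac{d}{dt}\int\frac{Wu^2}2=\int\Big(\frac{W_tu^2}2+\frac{W_xu^3}3+\frac{W_hu^4}{12}\Big)-\int J\,(Wu_{xx}+\cR),
\end{equation}
where subscripts on $W$ denote partial derivatives and
\[
\cR=2(W_x+W_hu)u_x+W_{xx}u+\tfrac32W_{xh}u^2+\tfrac12W_{hh}u^3 .
\]
The quartic term is dissipative when $W$ decreases in $h$. We write $\jb x=(1+x^2)^{1/2}$.

\begin{lemma}\label{Lloc}
There is an absolute constant $\e_1>0$ with the following property. Let $\e\le\e_1$, and let $h$ be a solution of (\ref{h}) on $-2\le t\le0$ such that
\begin{equation}\label{hyp}
h(x,t)\ge-A\jb x^2,\qquad\min_{|x|\le A}h(x,t)\le A\qquad(x\in\R,\ -2\le t\le0).
\end{equation}
Then on each interval $I=(-R,R)$, after a suitable function of $t$ is subtracted from $j$,
\begin{equation}\label{loc}
\sup_{-1\le t\le0}\|h\|_{H^1(I)}^2+\nu\int_{-1}^0\|u_{xx}\|_{L^2(I)}^2\le C_{A,R},\qquad
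\int_{-1}^0\|j\|_{L^2(I)}^2\le C_{A,R}\,\e^2\nu .
\end{equation}
If $\nu=1$, then also $|\p_x^nu(0,0)|\le C_{A,n}$ for all $n\ge0$.
\end{lemma}

\pf Here $C$ is absolute, while $C'$ may depend on $A$ and on a number $\delta$ chosen below.

\emph{Step 1.} Let $\rho=\jb x^{-4}$, $m(t)=\int h\rho$ and $\cU(t)=\int u^2\rho$. Note that $\int|u|\jb x^{-3}\le C\cU^{1/2}$. Since $|\rho'|+|\rho'''|+|\La\rho'|\le C\jb x^{-3}$,
\[
m'\le-\tfrac12\cU+C\cU^{1/2}\le-\tfrac14\cU+C .
\]
Integrating $u$ from the minimum point in (\ref{hyp}) gives $m\le C'+C'\cU^{1/2}$. Thus $m'\le-(m-C')_+^2/C'+C$, and so $m\le C'$ for $t\ge-3/2$. Together with the lower bound in (\ref{hyp}), this yields
\begin{equation}\label{st1}
\sup_{t\ge-3/2}\int|h|\rho+\int_{-3/2}^0\cU\,dt\le C'.
\end{equation}

\emph{Step 2.} Let $I_y^k=(y-k,y+k)$, and let $\chi$ be a cutoff in $I_y^4$ that equals $1$ on $I_y^3$. We have $\|\La(\chi u)\|_2\le C\|u\|_{H^1(I_y^4)}$. Off the diagonal the kernel of $\La$ is $-\pi^{-1}(x-z)^{-2}$. Hence the oscillation of $\La((1-\chi)u)$ on $I_y^2$ is at most $C\int|u(z)|\jb{z-y}^{-3}dz\le C\jb y^3\cU^{1/2}$. Subtracting a function of $t$ from $j$ and interpolating $u_x$, we obtain
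\begin{equation}\label{j}
\nu^{-1}\|j\|^2_{L^2(I_y^2)}\le C\e^2\big(\nu\|u_{xx}\|^2_{L^2(I_y^4)}+\jb y^6\cU\big).
\end{equation}
The same argument applies to any bounded interval.

\emph{Step 3.} For $0<\tau\le1/2$ put $t_\tau=\tau-3/2$ and
\[
Z(y,\tau)=\sup_{t\ge t_\tau}\|u\|^2_{L^2(I_y^1)}+\nu\int_{t_\tau}^0\|u_{xx}\|^2_{L^2(I_y^1)},\qquad
Z^*=\max_{|y'-y|\le3}Z(y',\tau/2).
\]
Let $M$ be $1$ plus the supremum of $|h|$ on $I_y^2\times[t_{\tau/2},0]$. By (\ref{st1}), $M\le C'(\jb y^4+\sqrt{Z^*})$. Take a cutoff $\zeta$ in $I_y^2\times(t_{\tau/2},0]$ that equals $1$ on $I_y^1\times[t_\tau,0]$, with $|\zeta_t|\le C/\tau$. We use (\ref{id}) with
\[
W=\zeta^2(1-\delta h/M),\qquad0<\delta\le1/2 .
\]
Since $|W_x|\le C\zeta$ and $W_h=-\delta\zeta^2/M$, Young's inequality bounds the first integrand on the right of (\ref{id}) by $C'(M+\tau^{-1})u^2$. On $I_y^2$, the Gagliardo-Nirenberg inequalities for $h$ minus its mean give
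\[
\|uu_x\|_2+\|u^2\|_2\le CM\|u\|_{H^2},\qquad\text{and hence}\qquad
\|\cR\|_2\le C\delta\|u_{xx}\|_2+C'\|u\|_2 .
\]
If $\e\le\delta$, it follows from (\ref{j}) that
\[
-\int J(Wu_{xx}+\cR)\le-\nu\int Wu_{xx}^2+C\delta\nu\|u_{xx}\|^2_{L^2(I_y^4)}+C'\jb y^6\cU .
\]
Integrating in time and using (\ref{st1}), we find
\[
Z(y,\tau)\le C\delta Z^*+C'(M+\tau^{-1})\jb y^6\le2C\delta Z^*+C'\tau^{-1}\jb y^{12}.
\]
The supremum of $\tau\jb y^{-12}Z(y,\tau)$ is finite, because $u$ is smooth and periodic. For a small absolute $\delta=\e_1$, the last inequality bounds this supremum by $C'$. With (\ref{st1}) and (\ref{j}), this proves (\ref{loc}).

\emph{Step 4.} Let $\nu=1$, and suppose that $h$ is bounded in $L^\infty_tH^k_x$, $k\ge1$, on a rectangle $(-R,R)\times(-\tau,0]$. If $\chi$ is a cutoff in a smaller such rectangle, then $(\p_t+\p_x^4)(\chi h)$ is bounded in $L_t^\infty H_x^{k-3}$. Indeed, $u^2$ lies locally in $H^{k-3}$; for $k\le2$ this follows from $L^1\subset H^{-1}$. The commutators, $\La^2h$ and the near part of $\La^3h$ have order at most three. The far part of $\La^3h$ has kernel $6\pi^{-1}(x-z)^{-4}$, so it and its derivatives are bounded by (\ref{st1}). Duhamel's formula now bounds $\chi h$ in $L^\infty_tH_x^{k+1/2}$. Iteration proves the last assertion. \qed

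\section{Comparison with the Hopf-Lax Formula}

Define
\[
S_\sigma g(x)=\min_y\Big\{g(y)+\frac{(x-y)^2}{2\sigma}\Big\}.
\]
These operators form a semigroup and do not increase distances in $L^\infty$. Also $(S_\sigma g)''\le1/\sigma$, and for Lipschitz $g$ we have $\p_\sigma S_\sigma g=-\frac12(\p_xS_\sigma g)^2$ almost everywhere.

\begin{theorem}\label{Tcomp}
There are absolute constants $\e_0\in(0,\frac12]$ and $C$ such that, if $\nu=1$ and $\e\le\e_0$, every solution of (\ref{h}) on $t\ge0$ satisfies
\begin{equation}\label{comp}
\|S_{\tau-t_1}h(t_1)-S_{\tau-t_2}h(t_2)\|_\infty\le C\big(1+t_2-t_1+(\tau-t_2)^{-1/2}\big)
\end{equation}
for $3\le t_1\le t_2<\tau$.
\end{theorem}

\pf We take $\e_0\le\e_1$. Fix $T$ and let
\[
K=\sup\big\{\sigma^{1/2}\|S_\sigma h(t)-S_{\sigma+s}h(t-s)\|_\infty:\ 0<s\le\sigma\le1,\ 3\sigma\le t\le T\big\}.
\]
This is finite, since $h_t$ and $h_x$ are bounded. It suffices to bound $K$ by an absolute constant. Indeed, (\ref{comp}) then follows by going back from $t_2$ to $t_1$ in steps of length at most $\sigma=\min(1,\tau-t)$. The errors of the steps with $\sigma<1$ form a geometric series.

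Suppose $K>1$, and choose $\sigma,s,t$ and a point $x$ at which the value $K/2$ is exceeded. Apply (S2) with $r=\sigma^{1/4}$, then (S3), and move $(x,t)$ to the origin. Now $\nu=K^{-2}$, and $\e$ has not increased. With $q_\tau(t)=S_{\tau-t}h(t)(0)$ we have
\begin{equation}\label{gap}
|q_1(0)-q_1(-s)|\ge\tfrac12\quad\text{for some }s\in(0,1].
\end{equation}
Let $t_*\in\{0,-s\}$ be the time at which $q_1$ is smaller. The map (S1) changes $S_\sigma h(t)$ by a translation and an affine function that depend only on $t+\sigma$. It thus preserves the norms in the definition of $K$, and it preserves $q_1$. We use it to move a minimizer for $q_1(t_*)$ to $y=0$. After a constant is added, $q_1(t_*)=h(0,t_*)=0$.

The definition of $K$, applied with $\sigma=1/2$ in at most four steps between $t$ and $0$, shows that
\[
|q_\tau(t)-q_\tau(t')|\le12\qquad(\tau\ge\tfrac12,\ -2\le t,t'\le0).
\]
Taking $\tau=1$ gives $h\ge-12-x^2/(2-2t)$. Thus $f=h+x^2/(1-2t)$ satisfies
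\begin{equation}\label{f}
f\ge-12+x^2/30\qquad(-2\le t\le0).
\end{equation}
Taking $\tau=1/2$ and using $q_{1/2}(t_*)\le0$ gives $\min f(\cdot,t)\le12$. Hence (\ref{hyp}) holds with $A=27$, and (\ref{loc}) holds on $I=(-20,20)$ with an absolute constant. In particular $\int_{-1}^0\|J\|^2_{L^2(I)}\le C\nu$.

\emph{Case $t_*=-s$.} Then $h(0,-s)=0$ and $h(x,0)\ge\frac12-\frac12x^2$. Test the inequality $h_t\le-J_x$ with a nonnegative mollifier supported in $(-\eta,\eta)$. Using the $H^1$ bound at time $-s$, we get
\[
\tfrac12-\tfrac12\eta^2\le C\eta^{1/2}+C_\eta\nu^{1/2}.
\]
A small fixed $\eta$ gives $\nu\ge c$.

\emph{Case $t_*=0$.} Then $f(0,0)=0$ and $f(\cdot,-s)\ge1/2$. With $B=-2x/(1-2t)$ and $v=f_x=u-B$, the equation becomes
\[
f_t+Bv+\tfrac12v^2+J_x=0 .
\]
Let $\Phi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. By (\ref{f}), $\Phi(f)$ is supported in $I$. Put $Y=\frac12\int\Phi(f)v^2$. Then $Y(-s)=0$. Also $Y(0)\ge c$ by the Cauchy-Schwarz inequality, because $f(\cdot,0)$ climbs from $0$ to $1/4$ inside $I$. As in (\ref{id}),
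\[
Y'=\int\Big(\frac{\Phi'v^4}{12}-\frac{B_x\Phi v^2}2\Big)-\int J(\Phi u_{xx}+\cR),\qquad\cR=2\Phi'vv_x+\tfrac12\Phi''v^3 .
\]
The first integral is at most $2Y$, and $-\nu\int\Phi u_{xx}^2\le0$. Since $\|v\|_{L^2(I)}\le C$, interpolation gives $\|\cR\|_2\le C(1+\|u_{xx}\|_{L^2(I)})^{3/4}$. Hence $\int_{-1}^0\|\cR\|_2^2\le C\nu^{-3/4}$. By Gronwall's inequality and (\ref{loc}),
\[
c\le Y(0)\le C\int_{-1}^0\!\int_I\big(|j\,u_{xx}|+|J\cR|\big)\le C(\e_0+\nu^{1/8}).
\]
If $\e_0$ is small enough, this again gives $\nu\ge c$.

In both cases $K=\nu^{-1/2}\le C$. \qed

\section{Absorbing Sets and Time Averages}

Let $\beta=\mu/\e_0$ and write the solution of (\ref{ks}) as $\beta^3u(\beta x,\beta^4t)$. The new $u$ has a periodic primitive $h$ that solves (\ref{h}) with $\nu=1$, $a=\beta^{-2}$ and $b=\alpha/\beta$, so that $\e\le\e_0$. In this section and the next, $L$ denotes the new period, which is $\beta$ times the old one. Since $6\beta^{-4}\le\mu^{-4}$, it suffices to prove Theorem \ref{Tup} for the new $u$ and for $t\ge6$, with $\mu$ replaced by $1$.

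For a Lipschitz function $g$ define
\[
\cM[g](x)=\sup_{y\ne x}\frac{(g(x)-g(y))_+}{|x-y|}.
\]
Its supremum is the Lipschitz constant of $g$, and it is dominated by the Hardy-Littlewood maximal function of $g'$. We shall use that
\begin{equation}\label{semi}
g''\le1/\sigma\quad\Longrightarrow\quad\cM[g]\le\cM[\tilde g]+2\sigma^{-1}\|g-\tilde g\|_\infty+\tfrac12 .
\end{equation}
For quotients with $|x-y|\ge\sigma$ this is clear. By concavity of $g(y)-(y-x)^2/2\sigma$, any other quotient exceeds the one at distance $\sigma$ on the same side by at most $1/2$.

Put $G(t)=S_1h(t-1)$. Its slope controls the solution pointwise.

\begin{lemma}\label{Lpt}
For $t\ge6$ and $n\ge0$, $\ |\p_x^nu(x,t)|\le C_n\big(1+\cM[G(t)](x)\big)^{1+n/3}$.
\end{lemma}

\pf We may take $x=0$ and $G(t)(0)=0$. Let $V=1+\cM[G(t)](0)$ and $\sigma=V^{-4/3}$. Then $G(t)(y)\ge-V|y|$. By (\ref{comp}),
\[
\|S_{t+\sigma-t'}h(t')-S_\sigma G(t)\|_\infty\le C\sigma^{-1/2}\qquad(t-2\sigma\le t'\le t).
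\]
Move $t$ to $0$ and apply (S2) with $r=\sigma^{1/4}$. This turns both $\sigma$ and $V$ into $1$. For $-2\le t'\le0$ we obtain
\[
h(y,t')\ge S_{1-t'}h(t')(y)\ge-C-|y|,\qquad S_{1-t'}h(t')(0)\le C .
\]
These imply (\ref{hyp}) with an absolute $A$. Lemma \ref{Lloc} bounds the rescaled $\p_x^nu(0,0)$. In the original variables the bound is $C_nr^{-3-n}=C_nV^{1+n/3}$. \qed

\noindent{\bf Proof of (\ref{sup}) and (\ref{l2}).} Let $N$ be the largest integer with $2^N\le\min(t/2,2+L)$, and put $g_k=S_{2^k}h(t-2^k)$ for $0\le k\le N$. Then $g_0=G(t)$ and $g_k''\le2^{-k}$. By (\ref{comp}), $\|g_k-g_{k+1}\|_\infty\le C2^k$. By periodicity, $|g_N'|\le2^{-N}L\le C(1+L/t)$.

Inequality (\ref{semi}) gives $\|g_k'\|_\infty\le\|g_{k+1}'\|_\infty+C$. Summing over $k$ and using Lemma \ref{Lpt} proves (\ref{sup}).

The measure $g_k''$ has mean zero and is at most $2^{-k}$, so its total variation over a period is at most $2^{1-k}L$. Therefore
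\[
\|g_k'\|_2^2-\|g_{k+1}'\|_2^2\le2\int_0^Lg_k'(g_k-g_{k+1})'=-2\int_0^L(g_k-g_{k+1})\,g_k''\le CL .
\]
Thus $\|g_0'\|_2^2\le CL\log(2+L)+CL^3/t^2$. Lemma \ref{Lpt} and the maximal theorem give (\ref{l2}). \qed

\noindent{\bf Proof of (\ref{avg}).} We use a distributional inequality of John-Nirenberg type. For $V\ge0$ and periodic Lipschitz $g$, let
\[
T_Vg(x)=\min_y\{g(y)+V|x-y|\},\qquad d_V[g]=g-T_Vg\ge0 .
\]
Then $\{d_V[g]>0\}=\{\cM[g]>V\}$. Write $d=d_V[g]$. On each component of $\{d>0\}$ the function $T_Vg$ is the minimum of two affine functions, hence concave, and $d$ vanishes at the end points. So $\int(T_Vg)'d'\ge0$, which means that
\[
\|g'\|_2^2-\|(T_Vg)'\|_2^2\ge\|d'\|_2^2 .
\]
Since $\cM[g]\le V+\cM[d]$, the maximal theorem gives $\|d'\|_2^2\ge cB^2|\{\cM[g]>V+B\}|$ for all $B>0$. The operators $T_V$ and $S_s$ commute, so the Hamilton-Jacobi equation for $S_sg$ and $S_sT_Vg$ yields
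\begin{equation}\label{dec}
\int_0^Ld_V[S_1g]+cB^2\int_0^1\big|\{\cM[S_sg]>V+B\}\big|\,ds\le\int_0^Ld_V[g].
\end{equation}

Put $D(t)=\int_0^Ld_V[G(t)]$ and $\omega_V(t)=|\{\cM[G(t)]>V\}|$, the measure being taken in one period. By (\ref{comp}), $\|G(t+s)-S_sG(t)\|_\infty\le C$ for $0\le s\le1$. This has two consequences. First, $\cM[G(t+s)]\le\cM[S_sG(t)]+C$ by (\ref{semi}). Second, $d_V[G(t+1)]\le d_V[S_1G(t)]+C$, which we use only where the left side is positive. With $g=G(t)$, (\ref{dec}) becomes
\[
D(t+1)-D(t)+cB^2\int_0^1\omega_{V+B+C}(t+s)\,ds\le C\omega_V(t+1).
\]
As $|G_x|\le L$, we have $0\le D\le L^3$ for every solution. Hence the quantities
\[
\bar\omega_V=\limsup_{T\to\infty}\ \sup_{u(0)}\ \frac1{TL}\int_6^T\omega_V\,dt\le1
\]
satisfy $\bar\omega_{V+B+C}\le CB^{-2}\bar\omega_V$. A large fixed $B$ gives $\bar\omega_V\le Ce^{-cV}$. Also $\omega_V=0$ for $V\ge L$. A finite sum over integer $V$ now bounds the average of $\exp(\frac c2\cM[G])$, and Lemma \ref{Lpt} gives (\ref{avg}). \qed

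\section{Dimension of the Attractor}

\noindent{\bf Proof of Theorem \ref{Tdim}.} The attractor contains the local unstable manifold of $u=0$. Counting the unstable Fourier modes gives the lower bound.

If $k_\alpha L<2\pi$ in the original variables, the energy decays and $\cA=\{0\}$. Otherwise we rescale as in Section 4. The new period satisfies $L\ge1$, and we must show that $\dim_F\cA\le CL$.

Let $\varphi_1,\dots,\varphi_m$ be smooth, of mean zero and orthonormal in $L^2(0,L)$, and put $\varrho=\sum\varphi_i^2$. The trace of the linearized operator on their span is
\[
\mathrm{Tr}=\sum_{i=1}^m\big(-\|\varphi_i''\|_2^2+a\|\varphi_i'\|_2^2+b\|\La^{3/2}\varphi_i\|_2^2\big)-\frac12\int_0^Lu_x\varrho .
\]
The periodic Lieb-Thirring inequality \cite[Appendix]{T} states that $\int\varrho^3\le C\sum\|\varphi_i'\|_2^2$. By scaling, its constant does not depend on $L$. Since $\sum\|\varphi_i''\|_2^2\ge cm^5L^{-4}$, Young's inequality gives
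\[
\mathrm{Tr}\le-\frac12\sum_i\|\varphi_i''\|_2^2+Cm+C\int_0^L|u_x|^{3/2}\le-cm^5L^{-4}+CL+C\int_0^L|u_x|^{3/2}.
\]
Let $q_m$ be the upper limit, as $T\to\infty$, of the supremum over trajectories in $\cA$ of $T^{-1}\int_0^T\sup_\varphi\mathrm{Tr}\,dt$. By (\ref{avg}) with $n=1$,
\[
q_m\le-cm^5L^{-4}+C_1L .
\]
The theorem of Constantin, Foias and Temam \cite[Ch.~V, \S3]{T} states that if $q_m<0$, then $\dim_F\cA\le m(1+\max_{i<m}(q_i)_+/|q_m|)$. For $m=\lceil C_2L\rceil$ with $C_2$ large we have $q_m\le-C_1L$, and so $\dim_F\cA\le2m$. \qed

\section{Solutions of Logarithmic Amplitude}

In this section $\alpha=0$ and we use the original variables. The upper bound in Theorem \ref{Tlow} follows from (\ref{sup}). For the lower bound we modulate a small periodic steady state, or roll. The equations for the local wavelength and the local mean velocity are elliptic in $(x,t)$, and to leading order the two are conjugate harmonic functions. A small step in the wavelength therefore produces a logarithm in the velocity.

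\subsection{Rolls and their spectra}

Bifurcation from a simple eigenvalue, in the class of odd $2\pi$-periodic functions, gives steady states $u=\phi(x/\ell)$ that are analytic in a small parameter $r$:
\[
\phi=2r\sin y-\frac{r^2}6\sin2y+O(r^3),\qquad\ell=1+\frac{r^2}{24}+O(r^4),
\]
\begin{equation}\label{roll}
\tfrac12\phi^2+\ell^{-1}\phi'+\ell^{-3}\phi'''=p=r^2+O(r^4).
\end{equation}
Changing the sign of $r$ shifts $\phi$ by $\pi$. Let
\[
\cL v=-\ell^{-4}v''''-\ell^{-2}v''-\ell^{-1}(\phi v)',
\]
and let $\cL_\xi=e^{-i\xi y}\cL e^{i\xi y}$ act on $2\pi$-periodic functions.

\begin{lemma}\label{Lspec}
Let $r>0$ be sufficiently small.
\begin{itemize}
\item[(i)] On functions of mean zero, $\cL_0$ has the simple eigenvalue $0$, with eigenfunction $\phi'$. The rest of its spectrum lies in $\mathrm{Re}\,\sigma<0$.
\item[(ii)] For $0<|\xi|\le\frac12$, $\cL_\xi$ has no eigenvalue with $\mathrm{Re}\,\sigma=\frac38|\xi|$.
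\end{itemize}
\end{lemma}

\pf By conjugation we may take $\xi\ge0$. At $r=0$ the eigenvalues are $(n+\xi)^2-(n+\xi)^4$, $n\in\Z$. They equal $\frac38\xi$ only for $\xi=\frac12$, $n\in\{0,-1\}$, and for $\xi=0$, $n\in\{0,\pm1\}$. The operators are uniformly sectorial. So it suffices to examine small neighborhoods of $(\xi,\sigma)=(\frac12,\frac3{16})$ and $(0,0)$.

Let $\xi=\frac12-d$. On the modes $n=0,-1$, first order perturbation theory gives the symmetric matrix
\[
\frac3{16}-\frac12\begin{pmatrix}d&r\\r&-d\end{pmatrix}.
\]
The two eigenvalues are thus $\frac3{16}\pm\frac12\sqrt{d^2+r^2}+O(d^2+r^2)$. Their real parts differ from $\frac38\xi=\frac3{16}-\frac38d$.

Near $(0,0)$ we eliminate the modes $|n|\ge2$. The eigenvalues are then the zeros of $\Delta=\det(\sigma-M)$, where $M$ is the reduced matrix in the basis $\sin y,\ \cos y,\ r$. By the shift symmetry $M$ is analytic in $\sigma$, $\xi$ and $\varrho=r^2$. Its third row is divisible by $\xi$, because $\cL$ is in divergence form. Inserting the expansions of $\phi$ and $\ell$, we find
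\[
M=\begin{pmatrix}-\varrho/6&-2i\xi&0\\2i\xi&0&-2\varrho\\-i\xi&0&0\end{pmatrix}+O(|\sigma|^2+\xi^2+\varrho^2).
\]
The reflection $y\mapsto-y$ shows that $\Delta$ is even in $\xi$. At $\xi=0$ it is divisible by $\sigma^2$, since the third row vanishes and $\cL_0\phi'=0$. Hence
\[
\Delta=\Delta_0+O\big((|\sigma|^2+\xi^2)(|\sigma|+\xi+\varrho)^2\big),\qquad
\Delta_0=\sigma^2(\sigma+\varrho/6)-4\xi^2(\sigma+\varrho).
\]
At $\xi=0$ the zeros are $0$, $0$ and $-\varrho/6+O(\varrho^2)$. One of the zeros at the origin belongs to the mean, and (i) follows.

For $\xi>0$ put $\sigma=\xi\zeta$ with $\mathrm{Re}\,\zeta=\frac38$. Then
\[
\Delta_0=\xi^2(\zeta^2-24)\Big(\xi\Gamma(\zeta)+\frac\varrho6\Big),\qquad
\Gamma(\zeta)=\zeta+\frac{10}{\zeta-\sqrt{24}}+\frac{10}{\zeta+\sqrt{24}} .
\]
On this line $|\zeta-\sqrt{24}|^2\ge20$ and $|\zeta+\sqrt{24}|^2\ge25$, so $|\mathrm{Im}\,\Gamma|\ge\frac1{10}|\mathrm{Im}\,\zeta|$. Also $\Gamma(\frac38)>0$. It follows that $|\xi\Gamma+\varrho/6|\ge c(|\sigma|+\varrho)$, and so $|\Delta_0|\ge c|\sigma|^2(|\sigma|+\varrho)$. As $\xi\le\frac83|\sigma|$, this dominates the error term. \qed

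Near any small $r>0$ the rolls may be parametrized analytically by $\ell$. We write $\phi(y;\ell)$ and $p(\ell)$, and note that $p'(\ell)=24+O(r^2)$. Fix $r$ so small that Lemma \ref{Lspec} holds and
\[
\gamma:=\sqrt{p'(\ell)/\ell}>4 .
\]
From now on constants may depend on $r$, but not on $L$.

\subsection{Modulated rolls}

Write $L=2\pi N(\ell+\kappa_*)$ with $N$ an integer and $|\kappa_*|\le2/N$. We look for $z=(\kappa,U,g,v)$, defined for $t\le0$ and $2\pi N$-periodic in $y$, such that a solution of (\ref{ks}) is given by
\begin{equation}\label{ans}
u(X(y,t),t)=w:=U+\phi(y;\ell+\kappa)+v,\qquad X_y=\ell+\kappa,\qquad X_t=U+g .
\end{equation}
With $D=(\ell+\kappa)^{-1}\p_y$, the equations are
\[
\cE_1z:=\kappa_t-U_y-g_y=0,\qquad\cE_2(z):=w_t+(w-U-g)Dw+D^2w+D^4w=0 .
\]
The expression $\cE_2$ vanishes when $\kappa$ and $U$ are constant and $g=v=0$. It is a finite sum of terms
\begin{equation}\label{terms}
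A(y,\kappa)\,z_1\cdots z_n,\qquad n\ge1 .
\end{equation}
Here $A$ is smooth and $2\pi$-periodic in $y$, and analytic in $\kappa$. Each $z_i$ is one of $\kappa_t$, $U_t$, $v_t$, $g$, $v$, or a $y$-derivative of $\kappa$, $U$ or $v$ of order between one and four. In each term, all the $z_i$ but at most one belong to the list
\begin{equation}\label{good}
v,\quad v_y,\quad\p_y^k\kappa,\quad\p_y^kU\qquad(1\le k\le4).
\end{equation}
The linear part of $\cE_2$ is
\[
\cE_2'z=U_t+v_t-\cL v-\ell^{-1}\phi'g+\phi_\ell\,\kappa_t+\sum_{k=1}^4\big(A_k\p_y^k\kappa+B_k\p_y^kU\big),
\]
with $2\pi$-periodic coefficients. The functions $\phi_\ell=\p_\ell\phi$ and $B_1=\phi/\ell$ have mean zero. The mean of $A_1$ is $\gamma^2$. To see this, put $\psi=\phi(y;\ell+\kappa)$. By (\ref{roll}),
\[
\tfrac12\psi^2+D\psi+D^3\psi=p(\ell+\kappa)+E(y,\kappa)\kappa_y+\cdots,
\]
where $E$ is periodic in $y$ and the omitted terms involve $\kappa_{yy}$, $\kappa_{yyy}$ or $\kappa_y^2$. Applying $D$ gives $A_1=\ell^{-1}(p'(\ell)+E_y(y,0))$.

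We now introduce norms. Let $\psum$ denote $N^{-1}$ times a sum over frequencies in $N^{-1}\Z$, and write $f=\psum\hat f(\eta)e^{i\eta y}$. For $\eta=n+\xi$, with $n\in\Z$ and $-\frac12<\xi\le\frac12$, put
\[
m(\eta,t)=(1+|\xi t|)\,e^{3|\xi t|/8}.
\]
This weight is even, $1$-periodic and submultiplicative in $\eta$. Define
\[
|f|_t^2=\psum m^2|\hat f|^2,\qquad\|f\|^2=\sup_{T\ge1}\int_{T\le1+|t|\le2T}|f(t)|_t^2\,dt .
\]
Summation over dyadic intervals shows that, for $T\ge1$,
\begin{equation}\label{win}
\int_I|f(t)|_t\,dt\le CT^{1/2}\|f\|\quad\text{for every interval $I\subset(-\infty,0]$ of length at most $T$.}
\end{equation}
Let $\cZ$ consist of the real $z$ for which $\kappa,U,g$ have frequencies in $|\eta|\le\xi_0$, and
\[
[z]=\|\kappa_t\|+\|\kappa_y\|+\|U_t\|+\|U_y\|+\|g\|+\|v_t\|+\|v\|+\|v_{yyyy}\|<\infty .
\]
The small constant $\xi_0$ is fixed in the next lemma. Let $\cZ_0$ be the subspace on which $\kappa$ has mean zero for all $t$, $\kappa(\cdot,0)=0$, and $U(\cdot,0)$ has mean zero. It is a Banach space.

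\begin{lemma}\label{Llin}
If $\xi_0$ is small, there is a linear map $\mathcal T$ with the following property. For real $F_1,F$ of finite norm, where $F_1$ has frequencies in $0<|\eta|\le\xi_0$, the element $z=\mathcal T(F_1,F)\in\cZ_0$ satisfies
\[
\cE_1z=F_1,\qquad\cE_2'z=F,\qquad[z]\le C(\|F_1\|+\|F\|).
\]
\end{lemma}

\pf Write $F=\psum e^{i\xi y}F_\xi(y)$ with $F_\xi$ of period $2\pi$, and similarly for $v$. The equations decouple in $\xi$. We extend the data by zero to $t>0$, and take real parts at the end.

Suppose that $\mathcal B=\cL_\xi-\frac38|\xi|$, or its restriction to an invariant subspace, has no imaginary spectrum. The Fourier transform in $t$ then inverts $\p_t-\mathcal B$ from $L^2_tL^2_y$ to $H^1_tL^2_y\cap L^2_tH^4_y$. The resolvent bounds persist in a strip. Shifting the contour shows that the inverse has norm at most $Ce^{-cd}$ between unit time intervals at distance $d$. This decay absorbs the variation of $1+|\xi t|$ and the passage to dyadic intervals. Consequently, if the resolvent bounds are uniform in $\xi$, we can solve $(\p_t-\cL_\xi)v_\xi=F_\xi$ with
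\begin{equation}\label{mr}
\|v_t\|+\|v\|+\|v_{yyyy}\|\le C\|F\| .
\end{equation}
For $|\xi|>\xi_0$ we take $\hat\kappa=\hat U=\hat g=0$ and apply this directly. Uniformity follows from Lemma \ref{Lspec}(ii) and compactness.

For $|\xi|\le\xi_0$ we take $v_\xi$ of mean zero. Let $\bar F_\xi$ be the mean of $F_\xi$, and consider first the triangular system
\begin{gather}
\hat\kappa_t-i\xi\hat U=\hat F_1,\qquad\hat U_t+i\gamma^2\xi\hat\kappa=\bar F_\xi,\label{slow}\\
(\p_t-\cL_0)v_\xi-\ell^{-1}\phi'\hat g=F_\xi-\bar F_\xi-\phi_\ell\hat\kappa_t-i\xi(A_1-\gamma^2)\hat\kappa-i\xi B_1\hat U .\label{fast}
\end{gather}
It differs from the full system by terms of norm at most $C\xi_0[z]$. By a Neumann series, it suffices to solve it with a bound independent of $\xi_0$.

For $\xi=0$, take $\hat\kappa=0$ and integrate $\hat U$ from $t=0$. For $\xi\ne0$, the combinations $Q_\pm=\gamma\hat\kappa\pm i\,\mathrm{sgn}(\xi)\hat U$ satisfy $\p_tQ_\pm=\pm\gamma|\xi|Q_\pm+F_\pm$, where $F_\pm=\gamma\hat F_1\pm i\,\mathrm{sgn}(\xi)\bar F_\xi$. Put
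\[
Q_-(t)=\int_{-\infty}^te^{-\gamma|\xi|(t-t')}F_-\,dt',\qquad
Q_+(t)=-e^{\gamma|\xi|t}Q_-(0)-\int_t^0e^{\gamma|\xi|(t-t')}F_+\,dt' .
\]
Then $\hat\kappa=0$ at $t=0$. Since $\gamma>4$ and $m(\xi,t)/m(\xi,t')\le e^{11|\xi||t-t'|/8}$,
\[
m(\xi,t)\,|\xi Q_\pm(t)|\le\int_{-\infty}^0|\xi|e^{-|\xi||t-t'|}\,m(\xi,t')\,(|F_+|+|F_-|)\,dt' .
\]
Let $T\le1+|t|\le2T$. The range $T/4\le1+|t'|\le4T$ is estimated by Young's convolution inequality, for each $\xi$. Outside this range the kernel is at most $C/\max(T,1+|t'|)$, uniformly in $\xi$. By Minkowski's inequality, that part contributes at most $CT^{-1/2}(\|F_1\|+\|F\|)$ to the norm $|\cdot|_t$. This bounds $\|\kappa_y\|$ and $\|U_y\|$, and (\ref{slow}) then bounds $\|\kappa_t\|$ and $\|U_t\|$.

The right side of (\ref{fast}) has mean zero. Choose $\hat g$ to cancel its spectral component along $\phi'$. By Lemma \ref{Lspec}(i), the argument for (\ref{mr}) applies to $\cL_0-\frac38|\xi|$ on the complementary invariant subspace, uniformly in $\xi$. This gives $v_\xi$. \qed

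Let $\|f\|_*$ be the supremum over $t$ of the norm of multiplication by $f(t)$ with respect to $|\cdot|_t$. It is an algebra norm. It dominates $\|f\|_\infty$, which is the supremum of the spectral radii. By submultiplicativity, $\|f\|_*\le\sup_t\psum m|\hat f|$. In particular, smooth $2\pi$-periodic functions of $y$ have norms bounded independently of $N$.

\begin{lemma}\label{Lmult}
If $z\in\cZ$, each function $f$ in (\ref{good}) satisfies $\|f\|_*\le C[z]$. If $z\in\cZ_0$, then also $\|\kappa\|_*\le C[z]$.
\end{lemma}

\pf We have $\psum m|\hat f|\le C(|f|_t+|f_y|_t)$. On a unit time interval $m$ varies by a bounded factor. The first claim therefore follows from the embedding $H^1_tL^2_y\cap L^2_tH^4_y\subset C_tH^2_y$ and the restriction on the frequencies of $\kappa$ and $U$.

Let $z\in\cZ_0$ and $\tau=\min(1+|t|,N)$. Since $|\p_tm|\le2|\xi|m$, the derivative of $t\mapsto|\kappa(t)|_t$ is at most $|\p_t\kappa|_t+2|\kappa_y|_t$ in size. If $|t|\le N$, integrate from time $0$. If $|t|>N$, integrate from $t'\in[t,t+N]$, use $|\kappa|_{t'}\le N|\kappa_y|_{t'}$, and average over $t'$. In both cases (\ref{win}) gives $|\kappa|_t\le C\tau^{1/2}[z]$. Next,
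\[
\frac{m(\eta+\eta',t)}{m(\eta,t)\,m(\eta',t)}\le\frac1{1+|\xi t|}+\frac1{1+|\xi't|}.
\]
For fixed $\eta+\eta'$, the sum $\psum$ of the square of the right side over $|\eta|\le\xi_0$ is at most $C/\tau$. The Cauchy-Schwarz inequality gives
\[
|\kappa f|_t\le C\tau^{-1/2}|\kappa|_t|f|_t\le C[z]\,|f|_t
\]
for every $f$. \qed

\subsection{Proof of Theorem \ref{Tlow}}

Let $0<\delta\le\xi_0$ be a small constant and let $N\ge1/\delta$. The functions
\[
\kappa^0=\kappa_*+\delta\sum_{1\le k\le\delta N}\frac{e^{\gamma kt/N}}k\sin\frac{ky}N,\qquad
U^0=-\gamma\delta\sum_{1\le k\le\delta N}\frac{e^{\gamma kt/N}}k\cos\frac{ky}N
\]
solve (\ref{slow}) with zero right sides. Their first derivatives satisfy $|\cdot|_t^2\le C\delta^2/(1+|t|)$. Define $g^0$ and $v^0$ by solving (\ref{fast}) with $F=0$, as above, and let $z^0=(\kappa^0,U^0,g^0,v^0)$. Only Bloch frequencies $|\xi|\le\delta$ occur in $z^0$. Hence
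\begin{equation}\label{res}
[z^0]\le C\delta,\qquad\|\cE_1z^0\|+\|\cE_2'z^0\|\le C\delta^2 .
\end{equation}

The partial sums of $\sum k^{-1}\sin k\theta$ are uniformly bounded, so $\|\kappa^0\|_\infty\le C\delta$ by Abel summation. Since $|m(\eta+\eta',t)/m(\eta',t)-1|\le m(\eta,t)-1$,
\begin{equation}\label{k0}
\|\kappa^0\|_*\le\|\kappa^0\|_\infty+\sup_t\psum(m-1)|\hat\kappa^0|
\le C\delta+C\delta\sup_t\sum_{k\ge1}\frac{|t|}Ne^{-k|t|/N}\le C\delta .
\end{equation}

Let $\mathcal N=\cE_2-\cE_2'$, and expand the coefficients in (\ref{terms}) in powers of $\kappa$. By Lemma \ref{Lmult}, (\ref{res}) and (\ref{k0}), on the ball $[z^1]\le\delta$ of $\cZ_0$ the map $z^1\mapsto\mathcal N(z^0+z^1)$ is bounded by $C\delta^2$ and has Lipschitz constant $C\delta$ in the norm $\|\cdot\|$. For small $\delta$, therefore,
\[
z^1\longmapsto-\mathcal T\big(\cE_1z^0,\ \cE_2'z^0+\mathcal N(z^0+z^1)\big)
\]
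is a contraction of this ball. Its fixed point satisfies $[z^1]\le C\delta^2$, and $z=z^0+z^1$ solves $\cE_1z=\cE_2(z)=0$.

We have $|\kappa|+|v|\le C\delta$, and $\kappa$ has mean $\kappa_*$. Thus (\ref{ans}) defines diffeomorphisms $X(\cdot,t)$ with $X(y+2\pi N,t)=X(y,t)+L$. It also defines an $L$-periodic solution $u$ of (\ref{ks}) for all $t\le0$. This solution lies locally in $H^1_tL^2_x\cap L^2_tH^4_x$, and so it is smooth.

It remains to estimate $U^1$ at $t=0$. For dyadic $T\in[1,N]$, let $P_T$ be the projection on $\frac1{2T}<|\eta|\le\frac1T$. The Cauchy-Schwarz inequality, averaging over $[-T,0]$, and (\ref{win}) give
\[
\|P_TU^1(0)\|_\infty\le CT^{-1/2}|P_TU^1(0)|_0\le CT^{-1/2}\int_{-T}^0\big(|\p_tU^1|_t+|\p_yU^1|_t\big)dt\le C\delta^2 .
\]
Hence $\|U^1(0)\|_\infty\le C\delta^2\log N$. On the other hand, $U^0(\cdot,0)$ has mean zero and $U^0(0,0)\le-\gamma\delta\log(\delta N)$. Therefore
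\[
\max u(\cdot,0)-\min u(\cdot,0)\ge\gamma\delta\log(\delta N)-C\delta^2\log N-C .
\]
If $\delta$ is fixed small enough, the right side is at least $c\log L$ for all large $L$.

A Galilean transformation gives $u$ mean zero without changing its oscillation. Since $u$ exists for all $t\le0$, (\ref{l2}) applied from arbitrarily early times shows that it is bounded in $L^2$. A trajectory that is bounded in the past lies in the maximal attractor. Thus $u(\cdot,0)\in\cA$, and the proof is complete. \qed

\section{Remarks}

The proofs of the upper bounds do not use the sign of $\alpha$. They hold for $\alpha<0$ as well, with $\mu=1+|\alpha|$.

Two questions are not settled here. First, the conjecture $\|u\|_2=O(L^{1/2})$ is proved by (\ref{avg}) in the time average, but (\ref{l2}) misses it at individual times by a factor $\sqrt{\log L}$. We do not know whether this factor is needed. Theorem \ref{Tlow} shows that it cannot be removed by way of a uniform bound on the amplitude. Second, the lower bound in Theorem \ref{Tlow} is proved only for $\alpha=0$. Its extension to $\alpha>0$ would require weighted estimates for the Hilbert transform in the coordinates (\ref{ans}).

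\end{document}
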